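\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Sadovskii vortices bounded by vortex sheets]{Existence and shape of Sadovskii vortices bounded by vortex sheets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1971 Sadovskii computed a family of steady planar Euler flows in which two eddies of opposite constant vorticity lie side by side in a uniform stream and are separated from it by a vortex sheet. The parameter of the family is the jump of Bernoulli's constant across the sheet. As far as we know, existence has been proved only when the jump is zero, so that there is no sheet.

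We prove that such a flow exists if and only if the normalized jump $\lambda$ lies in $[0,1)$. For $0<\lambda<1$, the sheet that we construct is an analytic graph, and it meets the axis of symmetry in cusps of order exactly $3/2$. The sheet is obtained as the free boundary of an energy minimizer whose monotonicity in two directions excludes singular points.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Background}
A classical question in fluid mechanics asks which solutions of the steady Euler system
\begin{equation}\label{euler}
(\mathbf u\cdot\nabla)\mathbf u+\nabla p=0,\qquad \dv\mathbf u=0
\end{equation}
describe separated viscous flows at large Reynolds number. Batchelor \cite{Ba1,Ba2} proposed that the limiting planar wake is closed and consists of two eddies of constant vorticity. The flow outside the eddies is irrotational and has a different Bernoulli constant, so the eddies are bounded by a vortex sheet.

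The basic example, with no body in the stream, was computed by Sadovskii \cite{Sa} and later by Moore, Saffman and Tanveer \cite{MST}. It also describes the large scale flow in asymptotic theories of the wake of a bluff body \cite{Ch}. By symmetry, it can be formulated in the half-plane $\HH=\{(x,y):y>0\}$ for a stream function $\psi$, with $\mathbf u=(\psi_y,-\psi_x)$ and speed one at infinity.

\begin{definition}\label{def}
Let $a>0$ and let $h\in C([-a,a])\cap C^1((-a,a))$ be positive in $(-a,a)$, with $h(\pm a)=0$. Suppose that the graph $\Gamma$ of $h$ over $(-a,a)$ has finite length, and put
\[
A=\{|x|<a,\ 0<y<h(x)\},\qquad \Omega=\HH\setminus\overline A .
\]
Let $\psi$ be a Lipschitz function on $\overline\HH$ whose restrictions $\psi^i$ to $A$ and $\psi^e$ to $\Omega$ are $C^1$ up to $\Gamma$. We call $(h,\psi)$ a \emph{Sadovskii vortex} with vorticity $\omega>0$ and jump $\lambda\in\R$ if
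\begin{equation}\label{fbp}
\left\{
\begin{aligned}
&\Delta\psi=\omega\ \text{ in }A,\qquad \Delta\psi=0\ \text{ in }\Omega,\\
&\psi=0\ \text{ on }\Gamma\cup\partial\HH,\\
&|\nabla\psi^e|^2-|\nabla\psi^i|^2=\lambda\ \text{ on }\Gamma,\\
&\psi-y\to0\ \text{ at infinity}.
\end{aligned}\right.
\end{equation}
\end{definition}

The computations in \cite{Sa,MST} indicate a family of solutions with $0\le\lambda<1$, whose eddies have cusped ends when $\lambda>0$. For $\lambda=0$ the velocity is continuous and the flow is a pair of vortex patches. This case was settled independently by Choi, Jeong and Sim and by Huang and Tong.

\begin{theorem}[\cite{CJS,HT}]\label{known}
The planar Euler equations have a traveling wave whose vorticity is an odd symmetric pair of bounded uniform patches touching along the axis of symmetry.
\end{theorem}

Theorem \ref{known} gives one end of Sadovskii's family. For $\lambda>0$, the vorticity has a singular part of unknown strength on $\Gamma$, and \eqref{fbp} becomes a two-phase Bernoulli problem whose free boundary has to reach the fixed boundary. To our knowledge, existence has remained open for every $\lambda>0$.

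\subsection{Main results}
We begin with a restriction on the jump.

\begin{theorem}\label{thmnon}
If a Sadovskii vortex with jump $\lambda$ exists, then $0\le\lambda<1$.
\end{theorem}

The main theorem shows that every value in this range occurs.

\begin{theorem}\label{thmex}
For every $\omega>0$ and $\lambda\in[0,1)$, there is a Sadovskii vortex $(h,\psi)$ with vorticity $\omega$ and jump $\lambda$ such that $\nabla(\psi-y)\in L^2(\HH)$. It has the following properties.
\begin{enumerate}
\item The functions $h$ and $\psi$ are even in $x$, the quotient $\psi/y$ is nondecreasing in $|x|$ and in $y$, and $h'<0$ on $(0,a)$.
\item If $\lambda>0$, then $h$ is real analytic on $(-a,a)$ and $|\nabla\psi|\ge\sqrt\lambda$ in $\Omega$.
\item If $\lambda>0$, then the extension of $h$ by zero belongs to $C^1(\R)$, and
\begin{equation}\label{cusp}
\lim_{x\uparrow a}\frac{h(x)}{(a-x)^{3/2}}\quad\text{exists and belongs to }(0,\infty).
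\end{equation}
\item If $\lambda=0$, then $h(x)/(a-x)\to\infty$ as $x\uparrow a$.
\end{enumerate}
\end{theorem}

\begin{remark}
In the frame of the fluid at infinity, these flows are traveling waves of finite energy. The strength of the sheet is $\lambda/(|\nabla\psi^e|+|\nabla\psi^i|)$, which is bounded away from zero when $\lambda>0$.
\end{remark}

\begin{remark}
The new existence statement is the one for $0<\lambda<1$. We include $\lambda=0$ because the construction covers it, and because part (4) shows how the sheet changes the contact with the axis. The right angle in part (4) was predicted by Saffman and Tanveer \cite{ST}.
\end{remark}

\begin{remark}
We do not prove uniqueness or continuous dependence on $\lambda$. Nor do we treat the wake of a prescribed body.
\end{remark}

\subsection{Related results}
The proof of Theorem \ref{known} in \cite{CJS} maximizes the kinetic energy among bounded vorticities, while the proof in \cite{HT} uses a fixed point argument for the patch boundary. The variational approach was extended in \cite{ACJSW} to more regular vorticity profiles. All these flows have continuous velocity. Childress \cite{Chi} studied slender eddies with a sheet by formal asymptotics.

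Rigorous work on the Prandtl--Batchelor problem with a sheet includes the variational formulas of Elcrat and Miller \cite{EM} and the existence theory of Acker \cite{Ac} for a closed convex sheet inside a bounded convex domain. Compactly supported flows with constant vorticity and free boundaries were recently obtained by bifurcation from discs and annuli in \cite{GWYZ}. The free boundaries in these existence results do not end on a wall.

\subsection{Key ideas of proofs}
Our plan comes from the work of Li, L\"u, Shahgholian and Xie \cite{LLSX} on stagnation regions in nozzles. They obtain the separating streamline as the free boundary of an energy minimizer with a nonsmooth potential. They then prove monotonicity in a cone of directions. This gives the separated region positive density at its boundary and rules out singular points. Finally, they study the contact with the wall. Their free boundary is of obstacle type, and we carry the plan over to a vortex sheet.

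The flow reverses in the eddy, so the vertical monotonicity of $\psi$ used in \cite{LLSX} is false here. The quantity that is monotone is $\psi/y$. We regard it as a function on $\R\times\R^3$, a device introduced by Ni \cite{Ni} for vortex rings and used for vortex pairs in \cite{Ya,Bu}. In these variables, both the vorticity and the Bernoulli jump carry weights that decrease away from the axis. Symmetrization therefore does not increase the energy, and it attaches the eddy to the axis. The use of symmetrization for free streamlines goes back to Garabedian and Spencer \cite{GS}.

A maximum principle for the pressure, in the spirit of Modica \cite{Mo}, gives a global bound on the speed. Monotonicity and the formula of Weiss \cite{We} show that every blow-up is a two-plane solution. The regularity theory of De Silva, Ferrari and Salsa \cite{DFS1,DFS2}, which extends the theory begun in \cite{ACF} to equations with a source, then applies. At the tips we use the hodograph variable of Levi-Civita. The exponent $3/2$ is familiar from the one-phase problem \cite{CLS}. Here its coefficient cannot vanish, because the outer speed is at least $\sqrt\lambda$ everywhere.

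\subsection{Organization of the paper}
Section \ref{secstream} relates \eqref{fbp} to the Euler system. Section \ref{secnon} contains two estimates for arbitrary Sadovskii vortices and the proof of Theorem \ref{thmnon}. A monotone minimizer is constructed in Section \ref{secmin}. Its free boundary is studied in Section \ref{secfb}, where the proof of Theorem \ref{thmex} is completed.

\subsection{Notation}
We identify $(x,y)$ with $z=x+iy$. The constant $C$ may change from line to line.

\medskip
\begin{tabular}{ll}
$D_r(z)$, $D_r$ & the open discs of radius $r$ about $z$ and about $0$\\
$t^\pm$ & $\max(\pm t,0)$\\
$\chi$ & the indicator function of $\{\psi>0\}$\\
$q_e$, $q_i$ & the speeds $|\nabla\psi^e|$ and $|\nabla\psi^i|$ on $\Gamma$\\
$K$ & the pair of closed eddies $\{|x|\le a,\ |y|\le h(x)\}$\\
$L$ & a Lipschitz constant of $\psi$\\
$d\ell$ & arc length
\end{tabular}

\section{Stream function formulation}\label{secstream}

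For a Lipschitz function $\psi$ on $\HH$, set
\[
\mathbf u=(\psi_y,-\psi_x),\qquad p=-\tfrac12|\nabla\psi|^2+\tfrac\lambda2\chi-\omega\psi^- .
\]
Twice the momentum flux $\mathbf u\otimes\mathbf u+p\,\mathrm{Id}$ is
\begin{equation}\label{T}
T=\bigl(|\nabla\psi|^2+\lambda\chi-2\omega\psi^-\bigr)\mathrm{Id}-2\nabla\psi\otimes\nabla\psi .
\end{equation}

\begin{proposition}
Let $(h,\psi)$ be a Sadovskii vortex. Extend $\psi$ oddly and $p$ evenly in $y$. Then $(\mathbf u,p)$ is a bounded weak solution of \eqref{euler} in $\R^2$.
\end{proposition}

\begin{proof}
The maximum principle gives $\psi<0$ in $A$ and $\psi>0$ in $\Omega$. The identity $(\mathbf u\cdot\nabla)\mathbf u=\frac12\nabla|\nabla\psi|^2-\Delta\psi\nabla\psi$ then yields \eqref{euler} in both sets. Along $\Gamma$, and along the axis away from $(\pm a,0)$, the velocity is tangential on both sides and $p$ is continuous. Hence the normal momentum flux is continuous there. The two tips are removable because the flux is bounded.
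\end{proof}

The scaling $\psi\mapsto s^{-1}\psi(s\,\cdot)$ preserves $\lambda$ and replaces $\omega$ by $s\omega$. For each $\lambda$, it is therefore enough to prove Theorem \ref{thmex} for one value of $\omega>0$.

\section{Analysis on the speeds and the range of the jump}\label{secnon}

In this section $(h,\psi)$ is any Sadovskii vortex. We first show that the inner speed is small on average near a tip.

\begin{lemma}\label{leminner}
For all $r>0$,
\begin{equation}\label{inner}
\int_{\Gamma\cap D_r(a)}q_i\,d\ell\le Cr^{7/4}.
\end{equation}
\end{lemma}

\begin{proof}
Use polar coordinates $(\rho,\theta)$ about $(a,0)$. The set $A$ is bounded and lies in $\{\pi/2<\theta<\pi\}$. For large $M$, the function
\[
M\rho^{7/4}\cos\bigl(\tfrac74(\theta-\tfrac{3\pi}4)\bigr)-\tfrac\omega4\rho^2
\]
is therefore nonnegative on $\overline A$. Its Laplacian is $-\omega$, so comparison in $A$ gives $\psi^-\le M\rho^{7/4}$.

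Extend $\psi^-$ by zero outside $A$. The function $\psi^-+\omega|z|^2/4$ is harmonic in $A$ and has the sub-mean value property at every other point. Thus $\mu=\Delta\psi^-+\omega$ is a nonnegative measure on $\R^2$. Its restriction to $\Gamma$ is $q_i\,d\ell$. Testing with a cutoff function gives
\[
\mu(D_r(a))\le C\sup_{D_{2r}(a)}\psi^-+Cr^2 .
\]
This proves \eqref{inner} for $r\le1$. For $r>1$ it holds because $q_i$ is bounded and $\Gamma$ has finite length.
\end{proof}

We turn to the outer flow. The boundary of $K$ is a rectifiable Jordan curve. Let $Z$ be the conformal map from $\{|\zeta|>1\}$ onto $\C\setminus K$ with $Z(\zeta)/\zeta\to c/2>0$ at infinity. It commutes with conjugation and extends homeomorphically to the boundary, with $Z(\pm1)=\pm a$. Define
\begin{equation}\label{w}
w(z)=\frac c2\Bigl(\zeta+\frac1\zeta\Bigr),\qquad z=Z(\zeta).
\end{equation}
Then $w$ maps $\C\setminus K$ conformally onto $\C\setminus[-c,c]$, and $w(z)-z$ has a real limit at infinity. The harmonic function $\operatorname{Im}w-\psi$ vanishes on $\partial\Omega$ and at infinity. Consequently
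\[
\psi=\operatorname{Im}w,\qquad w'=\psi_y+i\psi_x\quad\text{in }\Omega .
\]

\begin{lemma}\label{lemouter}
If $\lambda>0$, then $\sqrt\lambda\le|w'|\le L$ in $\C\setminus K$.
\end{lemma}

\begin{proof}
Only the lower bound needs proof. We use two facts on Hardy spaces \cite[Chapters 2 and 3]{Du}. The derivative of a conformal map from a disc onto a domain bounded by a rectifiable Jordan curve belongs to $H^1$. A function in $H^s$, $s>0$, whose boundary values are bounded by $M$ almost everywhere is bounded by $M$.

After an inversion, the first fact gives $Z'\in H^1$ on the exterior disc. Since $(1-\zeta^{-2})^{-1}\in H^{1/2}$, H\"older's inequality yields
\[
\frac1{w'(Z(\zeta))}=\frac{2Z'(\zeta)}{c(1-\zeta^{-2})}\in H^{1/3}.
\]
For $\zeta\ne\pm1$ on the unit circle, this function has modulus $1/q_e\le\lambda^{-1/2}$. The second fact gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmnon}]
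If $\lambda<0$, then $q_i\ge|\lambda|^{1/2}$ on $\Gamma$. For small $r$, the length of $\Gamma\cap D_r(a)$ is at least $r$. This contradicts \eqref{inner}.

If $\lambda\ge1$, then $|1/w'|\le1$ by Lemma \ref{lemouter}, with equality at infinity. The maximum modulus principle gives $w'\equiv1$. Then $K$ is a segment, which is impossible.
\end{proof}

\section{Existence of monotone energy minimizers}\label{secmin}

From now on $\lambda\in[0,1)$ is fixed. Integrals without a specified domain are taken over $\HH$.

\subsection{Set up}
Let $\dot H^1_0(\HH)$ be the completion of $C_c^\infty(\HH)$ in the norm $\|\nabla\varphi\|_2$. Put
\[
\mathcal X=\{\psi=y-\varphi:\ \varphi\in\dot H_0^1(\HH)\}.
\]
For $\psi\in\mathcal X$ we write
\[
V=\frac\varphi y=1-\frac\psi y,\qquad \widetilde V(x,Y)=V(x,|Y|)\quad\text{for }(x,Y)\in\R\times\R^3 .
\]
For $\varphi\in C_c^\infty(\HH)$, the identity $|\nabla\varphi|^2=y^2|\nabla V|^2+(yV^2)_y$ gives
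\begin{equation}\label{lift}
\int|\nabla\varphi|^2=\frac1{4\pi}\int_{\R^4}|\nabla\widetilde V|^2 .
\end{equation}
A line in $\R^4$ has zero capacity. Hence $\varphi\mapsto\widetilde V$ maps $\dot H^1_0(\HH)$ onto the functions in $\dot H^1(\R^4)$ that are radial in $Y$, and \eqref{lift} remains valid. Hardy's inequality in $\HH$ and Sobolev's inequality in $\R^4$ give
\begin{equation}\label{HS}
\int V^2\le4\|\nabla\varphi\|_2^2,\qquad \int y^2V^4\le C\|\nabla\varphi\|_2^4 .
\end{equation}

Let $S=\{\psi\le0\}$. For almost every $x$, a point $(x,t)\in S$ satisfies
\[
t^2\le\varphi(x,t)^2\le t\int_0^\infty\varphi_y(x,y)^2\,dy .
\]
It follows that
\begin{equation}\label{area}
|S\cap\{|x|>R\}|\le\int_{\{|x|>R\}}|\nabla\varphi|^2\qquad\text{for all }R\ge0 .
\end{equation}
On $S$ we have $V\ge1$ and $\psi^-\le yV\le yV^2$. Thus $\int\psi^-\le C\|\nabla\varphi\|_2^3$, by \eqref{HS}, \eqref{area} and the Cauchy--Schwarz inequality.

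For $\varepsilon>0$, set
\[
B_\varepsilon(t)=1-e^{-(t^-)^2/\varepsilon^2},\qquad G_\varepsilon(t)=\sqrt{\varepsilon^2+(t^-)^2}-\varepsilon ,
\]
and let $B_0=\one_{(-\infty,0]}$ and $G_0(t)=t^-$. For $\varepsilon\ge0$, define
\[
m_\varepsilon(\psi)=\int G_\varepsilon(\psi),\qquad
I_\varepsilon(\psi)=\int|\nabla\varphi|^2-\lambda\int B_\varepsilon(\psi)+\frac2{m_\varepsilon(\psi)},
\]
with $2/0=\infty$. Let $i_\varepsilon=\inf_{\mathcal X}I_\varepsilon$, which is finite. Since $B_\varepsilon\le B_0$, the estimate \eqref{area} gives
\begin{equation}\label{coer}
I_\varepsilon(\psi)\ge(1-\lambda)\|\nabla\varphi\|_2^2+\frac2{m_\varepsilon(\psi)} .
\end{equation}

We also have
\begin{equation}\label{inf}
\lim_{\varepsilon\to0}i_\varepsilon=i_0 .
\end{equation}
Indeed, $I_\varepsilon\ge I_0$. Conversely, given $\psi\in\mathcal X$ and $\delta>0$, the function $\hat\psi=y-(1+\delta)\varphi$ is strictly less than $\psi$ on $S$. By dominated convergence,
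\[
\lim_{\varepsilon\to0}I_\varepsilon(\hat\psi)\le I_0(\psi)+(2\delta+\delta^2)\|\nabla\varphi\|_2^2,
\]
and \eqref{inf} follows.

\subsection{Monotonicity and compactness}
Let $\mathcal M$ be the set of $\psi\in\mathcal X$ for which $V$ is nonnegative, even in $x$, and nonincreasing in $|x|$ and in $y$. This set is convex and closed, hence weakly closed.

\begin{lemma}\label{lemmon}
For $\varepsilon>0$, one has $i_\varepsilon=\inf_{\mathcal M}I_\varepsilon$.
\end{lemma}

\begin{proof}
Given $\psi\in\mathcal X$, replace $\widetilde V$ by its positive part. Next take the symmetric decreasing rearrangement in $Y$ for each $x$, and then the one in $x$ for each $Y$. Rearrangement preserves order, so the last operation keeps the monotonicity in $|Y|$. By the P\'olya--Szeg\H{o} inequality for Steiner symmetrizations \cite{BS}, none of these operations increases \eqref{lift}. The result thus corresponds to an element of $\mathcal M$.

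Each of the functions $N=B_\varepsilon$ and $N=G_\varepsilon$ has the form $N(t)=\int_0^{t^-}sk(s)\,ds$, with
\[
k(s)=2\varepsilon^{-2}e^{-s^2/\varepsilon^2}\quad\text{and}\quad k(s)=(\varepsilon^2+s^2)^{-1/2},
\]
respectively. In both cases $k$ is positive and decreasing. Since $\psi^-=y(V-1)^+$,
\[
\int N(\psi)=\frac1{4\pi}\int_0^\infty t\int_{\{\widetilde V>1+t\}}k(t|Y|)\,dx\,dY\,dt .
\]
The inner integral does not decrease under the rearrangement in $Y$, and it is unchanged by the other two operations. Hence $I_\varepsilon$ does not increase.
\end{proof}

\begin{lemma}\label{lemcomp}
Let $\varepsilon_n\to\varepsilon\ge0$, and let $\psi_n\in\mathcal M$ satisfy $I_{\varepsilon_n}(\psi_n)\le C$. Then a subsequence converges almost everywhere to some $\psi\in\mathcal M$, with
\[
m_{\varepsilon_n}(\psi_n)\to m_\varepsilon(\psi)>0,\qquad I_\varepsilon(\psi)\le\liminf_{n\to\infty} I_{\varepsilon_n}(\psi_n).
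\]
\end{lemma}

\begin{proof}
By \eqref{coer}, we may assume that $\varphi_n\to\varphi$ weakly in $\dot H^1_0(\HH)$, in $L^2$ on bounded sets, and almost everywhere. Also, $m_{\varepsilon_n}(\psi_n)$ is bounded away from zero. Monotonicity and \eqref{HS} give
\begin{equation}\label{decay}
|x|\,y^3\,V_n(x,y)^4\le C .
\end{equation}
Let $S_n=\{\psi_n\le0\}$. On $S_n\cap\{|x|>R\}$ we have $y\le CR^{-1/3}$, so
\[
\int_{\{|x|>R\}}\psi_n^-\le CR^{-1/3}|S_n|^{1/2}\|V_n\|_2\le CR^{-1/3}.
\]
The second inequality in \eqref{HS} gives
\[
\int_{\{y>R\}}\psi_n^-\le CR^{-1},\qquad |S_n\cap\{y>R\}|\le CR^{-2}.
\]
These bounds and the local convergence prove that $m_{\varepsilon_n}(\psi_n)\to m_\varepsilon(\psi)$.

By \eqref{area}, the region $|x|>R$ makes a nonnegative contribution to the sum of the first two terms of $I_{\varepsilon_n}(\psi_n)$. That sum is therefore at least
\[
\int_{\{|x|<R\}}|\nabla\varphi_n|^2-\lambda\int_{\{|x|<R,\ y<R\}}B_{\varepsilon_n}(\psi_n)-CR^{-2}.
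\]
We have $\limsup B_{\varepsilon_n}(\psi_n)\le B_\varepsilon(\psi)$ almost everywhere, including when $\varepsilon=0$. Let $n\to\infty$, using Fatou's lemma and weak lower semicontinuity, and then let $R\to\infty$.
\end{proof}

By the last two lemmas, for each $\varepsilon>0$ there is $\psi_\varepsilon\in\mathcal M$ minimizing $I_\varepsilon$ over $\mathcal X$.

\subsection{Uniform estimate for the speed}

\begin{lemma}\label{lemlip}
There is a constant $L$ such that $|\nabla\psi_\varepsilon|\le L$ in $\HH$ for all small $\varepsilon>0$.
\end{lemma}

\begin{proof}
Write $\psi=\psi_\varepsilon$ and $\omega_\varepsilon=m_\varepsilon(\psi)^{-2}$. By \eqref{area}--\eqref{inf}, the quantities $\|\nabla\varphi\|_2$, $|S|$ and $\omega_\varepsilon$ are bounded independently of $\varepsilon$.

\emph{Step 1. The equation.} The Euler--Lagrange equation is
\[
\Delta\psi=F'(\psi),\qquad F=-\tfrac\lambda2B_\varepsilon-\omega_\varepsilon G_\varepsilon .
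\]
The function $F'$ is bounded and Lipschitz, and it vanishes on $[0,\infty)$. Hence $\psi\in C^{2,\gamma}_{loc}(\overline\HH)\cap W^{3,s}_{loc}(\HH)$ for all $\gamma<1$ and $s<\infty$. Since $\nabla\varphi\in L^2(\HH)$ and $\Delta\varphi\in L^4(\HH)$, the interior and boundary gradient estimates on unit discs show that $\nabla\varphi\to0$ at infinity. Integration along vertical lines then shows that $S$ is bounded. Let $M=\max\psi^-$.

\emph{Step 2. Maximum principle for the pressure.} Put $P=\frac12|\nabla\psi|^2-F(\psi)$. Differentiation gives
\[
\nabla P=(D^2\psi-\Delta\psi\,\mathrm{Id})\nabla\psi,\qquad \Delta P=|D^2\psi|^2-(\Delta\psi)^2=-2\det D^2\psi .
\]
By the Cayley--Hamilton theorem, $D^2\psi\,\nabla P=-(\det D^2\psi)\nabla\psi$. Thus
\[
\Delta P=\frac{2D^2\psi\,\nabla\psi}{|\nabla\psi|^2}\cdot\nabla P\qquad\text{where }\nabla\psi\ne0 .
\]
The right side is H\"older continuous, so this equation holds classically. On $\partial\HH$ we have $\psi_x=\psi_{xx}=0$, and hence $P_y=0$. At infinity, $P\to\frac12$.

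Suppose that $\sup P>\frac12+\omega_\varepsilon M$. Then the maximum of $P$ is attained on a nonempty compact subset of $\overline\HH$. On this set $\nabla\psi\neq0$, because $-F(\psi)\le\frac\lambda2+\omega_\varepsilon M$. By the strong maximum principle and Hopf's lemma, the set is also relatively open in $\overline\HH$, which is impossible. Since $F\le0$, we obtain
\[
|\nabla\psi|^2\le L_\varepsilon^2:=1+2\omega_\varepsilon M .
\]

\emph{Step 3. The bound on $M$.} The disc of radius $M/L_\varepsilon$ about a minimum point of $\psi$ lies in $S$. Hence $\pi M^2\le|S|(1+2\omega_\varepsilon M)$. This bounds $M$, and so $L_\varepsilon$, uniformly.
\end{proof}

\subsection{The limiting minimizer}

\begin{proposition}\label{proplim}
There are $\omega>0$ and a Lipschitz function $\psi\in\mathcal M$ with the following properties.
\begin{enumerate}
\item $\{\psi\le0\}=\{(x,y)\in\HH:y\le h(x)\}$, where $h\ge0$ is bounded, even, nonincreasing in $|x|$, positive near $0$, and tends to zero at infinity.
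\item $\psi$ is harmonic in $\{\psi>0\}$. The interior of $\{\psi\le0\}$ is $\{\psi<0\}$, and $\Delta\psi=\omega$ there.
\item The tensor \eqref{T} satisfies $\dv T=0$ in $\HH$ in the sense of distributions.
\item If $\lambda=0$, then $\Delta\psi=\omega\one_{\{\psi<0\}}$ in $\HH$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemmas \ref{lemcomp} and \ref{lemlip} and by \eqref{inf}, a sequence $\psi_{\varepsilon_n}$ with $\varepsilon_n\to0$ converges locally uniformly to an $L$-Lipschitz function $\psi\in\mathcal M$ that minimizes $I_0$ over $\mathcal X$. Put $\omega=m_0(\psi)^{-2}=\lim\omega_{\varepsilon_n}$.

The form of $\{\psi\le0\}$ and the monotonicity of $h$ follow from $\psi\in\mathcal M$. The function $h$ is positive near $0$ because $m_0(\psi)>0$. The bound \eqref{decay} holds for $V$, so $h\to0$ at infinity. It also gives $\psi(1,y)\ge y/2$ for large $y$. Then $\psi(0,y)\ge y/2-L$, so $h(0)$ is finite. This proves (1).

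Each $\psi_\varepsilon$ is harmonic where it is positive, and so is $\psi$. Let $\eta\ge0$ be a test function supported in the interior of $\{\psi\le0\}$. For $t>0$, replacing $\psi$ by $\psi-t\eta$ leaves $\{\psi\le0\}$ unchanged and increases $m_0$ by $t\int\eta$. Minimality gives $\Delta\psi\ge\omega$ in that interior. Hence $\psi<0$ there, and variations of both signs give $\Delta\psi=\omega$. This proves (2).

For $\xi\in C_c^\infty(\HH;\R^2)$, let $\psi^t=\psi\circ(\mathrm{id}+t\xi)^{-1}$. Since $\int\partial_y(\psi^t-\psi)=0$ and $\int\dv\xi=0$, a change of variables gives
\[
0=\frac d{dt}I_0(\psi^t)\Big|_{t=0}=\int T:D\xi ,
\]
which is (3). Finally, if $\lambda=0$, then $0\le\Delta\psi_\varepsilon\le\omega_\varepsilon$, so $\Delta\psi\in L^\infty$. The set $\{\psi=0\}$ has measure zero by (1) and (2), and (4) follows.
\end{proof}

\section{Analysis on the free boundary}\label{secfb}

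Let $\psi$, $h$ and $\omega$ be as in Proposition \ref{proplim}. In this section we write
\[
A=\{\psi<0\},\quad \Omega=\{\psi>0\},\quad \Gamma=\HH\cap\partial\Omega,\quad a=\sup\{x:h(x)>0\},
\]
and we verify that these objects are as in Definition \ref{def}.

\subsection{Boundedness of the eddy and far field behavior}

\begin{lemma}\label{lembdd}
One has $a<\infty$, and $\psi-y=O(1/|z|)$ at infinity.
\end{lemma}

\begin{proof}
Suppose that $a=\infty$. Then $\psi$ is smooth up to $\partial\HH$ near every point of the axis. For $x_0>1$, put $d=h(x_0-1)$ and
\[
v=Ly(x-x_0)^2+\bigl(\tfrac\omega2+Ld\bigr)y(d-y).
\]
In $A\cap\{|x-x_0|<1\}$ we have $y<d$ and $\Delta v\le-\omega$. Since $\psi^-\le Ly$, we have $\psi^-\le v$ on the boundary of this set, and hence inside it. Therefore
\[
|\psi_y(x_0,0)|\le\bigl(\tfrac\omega2+Ld\bigr)d\to0\qquad\text{as }x_0\to\infty .
\]

Choose $\eta\in C_c^\infty(\R^2)$ with $\int_\R\eta(x,0)\,dx=1$, and let $\eta_n=\eta(x-n,y)$. On the axis, $T_{22}=-\psi_y^2$. Since $\dv T=0$,
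\[
\int Te_2\cdot\nabla\eta_n=\int_\R\psi_y(x,0)^2\,\eta_n(x,0)\,dx\to0 .
\]
On the other hand, $\nabla\varphi\in L^2$ and $h\to0$ at infinity. The translates $Te_2(x+n,y)$ therefore converge to $(0,\lambda-1)$ in $L^1$ on bounded sets. So the left side tends to $1-\lambda>0$, a contradiction.

Thus $a<\infty$. The odd extension of $\varphi$ is harmonic outside a compact set and has finite Dirichlet integral. Its expansion at infinity gives $\varphi=O(1/|z|)$.
\end{proof}

\subsection{Regularity of the vortex sheet}
Here and in Subsection \ref{seccusp} we assume $\lambda>0$. The next lemma uses monotonicity to exclude singular points.

\begin{lemma}\label{lemblow}
Let $z_0\in\Gamma$. There are a sequence $r_n\to0$, a unit vector $\nu$, and $\alpha,\beta\ge0$ with $\alpha^2-\beta^2=\lambda$, such that
\begin{equation}\label{twoplane}
\psi_n(z):=\frac{\psi(z_0+r_nz)}{r_n}\to\alpha(z\cdot\nu)^+-\beta(z\cdot\nu)^-
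\end{equation}
locally uniformly. Moreover, for every $\delta>0$ and all large $n$,
\begin{equation}\label{flat}
\{z\cdot\nu\le-\delta\}\cap D_1\subset\{\psi_n\le0\}\cap D_1\subset\{z\cdot\nu\le\delta\}.
\end{equation}
The only point of $\Gamma$ with $x=0$ is $(0,h(0))$, and there $\nu=e_2$.
\end{lemma}

\begin{proof}
\emph{Step 1. Homogeneity.} In this step we take $z_0$ as the origin. Test the equations in $\Omega$ and $A$ with $\eta(\psi^\pm-\delta)^+$, where $\eta\in C_c^\infty(\HH)$, and let $\delta\to0$. This gives
\begin{equation}\label{outervar}
\dv(\psi\nabla\psi)=|\nabla\psi|^2-\omega\psi^- .
\end{equation}
Since $\psi^-\le L|z|$, this identity and $\dv T=0$ give, for almost every small $r$,
\begin{align*}
\int_{D_r}|\nabla\psi|^2&=\int_{\partial D_r}\psi\psi_r+O(r^3),\\
2\lambda\int_{D_r}\chi&=r\int_{\partial D_r}\bigl(|\nabla\psi|^2+\lambda\chi-2\psi_r^2\bigr)+O(r^3).
\end{align*}
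It follows that the bounded function
\[
W(r)=r^{-2}\int_{D_r}\bigl(|\nabla\psi|^2+\lambda\chi\bigr)-r^{-3}\int_{\partial D_r}\psi^2
\]
satisfies $W'(r)=2r^{-2}\int_{\partial D_r}(\psi_r-\psi/r)^2+O(1)$. Hence $|z|^{-4}(z\cdot\nabla\psi-\psi)^2$ is integrable near the origin. Along some sequence $r_n\to0$, the functions $\psi_n$ therefore converge locally uniformly to a function $\psi_*$ that is homogeneous of degree one.

\emph{Step 2. The limit equation.} The function $\psi_*$ is harmonic where it is nonzero, so it satisfies \eqref{outervar} with $\omega=0$. Passing to the limit in the rescaled form of \eqref{outervar} shows that $\int\eta|\nabla\psi_n|^2\to\int\eta|\nabla\psi_*|^2$ for all test functions $\eta$. Thus $\nabla\psi_n\to\nabla\psi_*$ in $L^2_{loc}$.

By monotonicity, the indicators of $\{\psi_n>0\}$ are bounded in $BV_{loc}$. We may assume that they converge in $L^1_{loc}$ to an indicator function $\chi_*$. Then $\chi_*=1$ where $\psi_*>0$, and $\chi_*=0$ where $\psi_*<0$.

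By homogeneity, each component of $\{\psi_*\neq0\}$ is a half-plane on which $\psi_*$ is linear. So there is a unit vector $\nu$ such that $\psi_*$ is a multiple of $z\cdot\nu$ on each side of $\{z\cdot\nu=0\}$. For such a function, $\dv(\nabla\psi_*\otimes\nabla\psi_*)=\nabla|\nabla\psi_*|^2$. The limit of $\dv T=0$ therefore says that
\begin{equation}\label{const}
|\nabla\psi_*|^2-\lambda\chi_*\quad\text{is constant}.
\end{equation}
If $\chi_*$ is not constant, then \eqref{const} forces it to be the indicator of one of the two half-planes. Choosing the sign of $\nu$ so that $\chi_*=\one_{\{z\cdot\nu>0\}}$, we obtain \eqref{twoplane} with $\alpha^2-\beta^2=\lambda$.

\emph{Step 3. Both phases have positive density.} Let $z_0=(x_0,y_0)$. If $x_0>0$, monotonicity gives
\[
\psi\le0\ \text{ in }(0,x_0)\times(0,y_0),\qquad \psi>0\ \text{ in }(x_0,\infty)\times(y_0,\infty).
\]
Thus $\chi_*$ is not constant. The case $x_0<0$ is symmetric.

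Now let $z_0=(0,h(0))$. Then $\psi>0$ for $y>h(0)$, so $\chi_*=1$ in the upper half-plane. Hopf's lemma gives $\psi_*(e_2)>0$, while $\psi_*(-e_2)\le0$. If $\chi_*\equiv1$, then $\psi_*\ge0$, and \eqref{const} makes $\psi_*$ a multiple of $|z\cdot\nu|$. This is incompatible with $\psi_*(e_2)\neq\psi_*(-e_2)$. Hence $\chi_*$ is not constant and $\nu=e_2$. In particular $h(0+)=h(0)$, since otherwise $\chi_*\equiv1$. So $\Gamma$ has no other point with $x=0$.

\emph{Step 4. Flatness.} The second inclusion in \eqref{flat} follows from \eqref{twoplane} and $\alpha>0$. For the first, note that every point of $\{\psi_n>0\}$ is the vertex of a quadrant contained in this set. If the inclusion failed for infinitely many $n$, these quadrants would contradict the convergence of the indicators to $\one_{\{z\cdot\nu>0\}}$.
\end{proof}

We recall the regularity theory for the problem
\begin{equation}\label{visc}
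\begin{gathered}
\Delta v=0\ \text{ in }\{v>0\},\qquad \Delta v=f\ \text{ in }\operatorname{int}\{v\le0\},\\
|\nabla v^+|^2-|\nabla v^-|^2=1\ \text{ on }\partial\{v>0\}.
\end{gathered}
\end{equation}
The last condition is meant in the viscosity sense. A test function $\phi$ is continuous, has a $C^2$ free boundary $\partial\{\phi>0\}$, and is $C^2$ up to it from each side. If $\phi$ touches $v$ from below at a point of both free boundaries, one requires $|\nabla\phi^+|^2-|\nabla\phi^-|^2\le1$ there. If it touches from above, one requires the reverse inequality.

\begin{theorem}[De Silva, Ferrari and Salsa \cite{DFS1,DFS2}]\label{DFS}
For each $L_0>0$ there is $\delta_0>0$ with the following property. Let $v$ be an $L_0$-Lipschitz viscosity solution of \eqref{visc} in $D_1$, where $f$ is a constant with $|f|\le1$ and $0\in\partial\{v>0\}$. Suppose that $v$ satisfies the inclusions \eqref{flat} with $\delta=\delta_0$. Then $\partial\{v>0\}\cap D_{1/2}$ is a $C^{1,\gamma}$ graph in the direction $\nu$, with exponent and norm controlled by $L_0$. This graph is real analytic.
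\end{theorem}

\begin{proposition}\label{propreg}
The function $h$ is continuous on $\R$ and analytic on $(-a,a)$, with $h'<0$ on $(0,a)$. The functions $\psi^e$ and $\psi^i$ are smooth up to $\Gamma$, and $q_e^2-q_i^2=\lambda$.
\end{proposition}

\begin{proof}
\emph{Step 1. Analyticity of $\Gamma$.} Suppose that a test function touches $\psi$ at $z_0\in\Gamma$. Its blow-up has the form $\alpha_1(z\cdot e)^+-\beta_1(z\cdot e)^-$, with $\alpha_1,\beta_1\ge0$ and $|e|=1$. We compare this with \eqref{twoplane}. If the contact is from below, then either $\alpha_1=0$, or $e=\nu$, $\alpha_1\le\alpha$ and $\beta_1\ge\beta$. In both cases $\alpha_1^2-\beta_1^2\le\lambda$. If the contact is from above, then $e=\nu$, $\alpha_1\ge\alpha$ and $\beta_1\le\beta$, so $\alpha_1^2-\beta_1^2\ge\lambda$.

Thus $\psi/\sqrt\lambda$ is a viscosity solution. By \eqref{flat}, Theorem \ref{DFS} applies to $\psi_n/\sqrt\lambda$ for large $n$. Hence $\Gamma$ is an analytic curve, and $\psi^e$ and $\psi^i$ are smooth up to it. By \eqref{twoplane},
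\begin{equation}\label{jump}
\nabla\psi^e=q_e\nu,\qquad\nabla\psi^i=q_i\nu,\qquad q_e^2-q_i^2=\lambda\quad\text{on }\Gamma,
\end{equation}
where $\nu$ is the unit normal pointing into $\Omega$.

\emph{Step 2. Strict monotonicity.} At a point of $\Gamma$ with $x>0$, both components of $\nu$ are nonnegative. Suppose that $\nu$ is $e_1$ or $e_2$. Differentiating $q_e^2-q_i^2=\lambda$ along $\Gamma$ gives, at this point,
\begin{equation}\label{tang}
q_e\psi^e_{xy}=q_i\psi^i_{xy}.
\end{equation}

If $\nu=e_2$, then $\psi_x\ge0$ vanishes at the point from both sides. In the connected set $\Omega\cap\{x>0\}$ it is harmonic. It is not identically zero there, since otherwise $\psi=y$ in this set. Hopf's lemma gives $\psi^e_{xy}>0$, whereas $\psi^i_{xy}\le0$. This contradicts \eqref{tang}.

If $\nu=e_1$, then the nonnegative function
\begin{equation}\label{U}
U=y\psi_y-\psi=y^2\partial_y(\psi/y)
\end{equation}
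vanishes at the point from both sides. Its derivative $U_x=y\psi_{xy}-\psi_x$ is therefore nonnegative on the outer side and nonpositive on the inner side. By \eqref{tang},
\[
q_e^2\le yq_e\psi^e_{xy}=yq_i\psi^i_{xy}\le q_i^2,
\]
which contradicts $\lambda>0$.

So $\Gamma$ has no vertical tangent, and its only horizontal tangent is at $x=0$. A jump of $h$, including one at $\pm a$, would produce a vertical segment in $\Gamma$. The assertions about $h$ follow.
\end{proof}

By Lemma \ref{lembdd} and Proposition \ref{propreg}, the pair $(h,\psi)$ is a Sadovskii vortex. The length of $\Gamma$ is finite because $h$ is monotone on each side of $0$. The results of Section \ref{secnon} are now available.

\subsection{Asymptotic behavior at the cusps}\label{seccusp}

\begin{proposition}\label{propcusp}
The relation \eqref{cusp} holds, and $h'(x)\to0$ as $x\uparrow a$.
\end{proposition}

\begin{proof}
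\emph{Step 1. The hodograph variable.} In \eqref{w}, put $\sigma=(\zeta-1)/(\zeta+1)$. Then $\sigma$ ranges over the right half-plane, and
\[
w=c\,\frac{1+\sigma^2}{1-\sigma^2}.
\]
The values $\sigma=0$ and $\sigma=1$ correspond to $z=a$ and $z=\infty$. The ray $\sigma=is$, $s>0$, corresponds to $\Gamma$.

Let $\Lambda(\sigma)=\log(w'(z)/\sqrt\lambda)$, with the branch that is real for $\sigma>0$. By Lemma \ref{lemouter}, $\operatorname{Re}\Lambda$ is bounded and nonnegative. Its boundary value at $\pm is$ is
\[
\tau(s)=\tfrac12\log(1+q_i^2/\lambda)\le q_i/\sqrt\lambda .
\]
The Poisson formula gives
\begin{equation}\label{poisson}
\Lambda(\sigma)=\frac{2\sigma}\pi\int_0^\infty\frac{\tau(s)}{\sigma^2+s^2}\,ds .
\end{equation}
Since $\Lambda(1)=-\frac12\log\lambda>0$, the function $\tau$ is not identically zero.

\emph{Step 2. Expansion of $\Lambda$.} For $0<s\le2$, Lemma \ref{lemouter} gives $|z(is)-a|\le Cs^2$ and $s\,ds\le C\,d\ell$. By \eqref{inner},
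\[
t\int_t^{2t}\tau\,ds\le Ct^{7/2}\qquad\text{for }0<t\le1 .
\]
Summing over dyadic intervals and using the boundedness of $\tau$, we obtain
\begin{equation}\label{tau}
\int_0^t\tau\,ds\le Ct^{5/2}\qquad\text{for all }t>0 .
\end{equation}
Hence
\[
\kappa=\frac2\pi\int_0^\infty\frac{\tau(s)}{s^2}\,ds\in(0,\infty).
\]
Write $\sigma=\rho e^{i\theta}$ with $|\theta|<\pi/2$. Then $|\sigma^2+s^2|\ge(\rho^2+s^2)\cos\theta$. From \eqref{poisson} and \eqref{tau},
\[
|\Lambda(\sigma)-\kappa\sigma|\le\frac{2\rho^3}{\pi\cos\theta}\int_0^\infty\frac{\tau(s)\,ds}{s^2(\rho^2+s^2)}\le\frac{C\rho^{3/2}}{\cos\theta}.
\]
Both $\Lambda$ and $\kappa\sigma$ have nonnegative real part. Therefore
\[
|e^{-\Lambda}-e^{-\kappa\sigma}|\le\min\{2,|\Lambda-\kappa\sigma|\}\le C\rho^{5/4}(\cos\theta)^{-5/6}.
\]

\emph{Step 3. The shape of the tip.} For $\rho\le\frac12$, it follows that
\[
\frac{dz}{d\sigma}=\frac{4c\,\sigma\,e^{-\Lambda}}{\sqrt\lambda\,(1-\sigma^2)^2}
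=\frac{4c}{\sqrt\lambda}(\sigma-\kappa\sigma^2)+O\bigl(\rho^{9/4}(\cos\theta)^{-5/6}\bigr).
\]
Integrate from $0$ to $s$ along the real axis, and then from $s$ to $is$ along the circle. The factor $(\cos\theta)^{-5/6}$ is integrable, so
\[
z(is)=a-\frac{2c}{\sqrt\lambda}s^2+i\,\frac{4c\kappa}{3\sqrt\lambda}s^3+O(s^{13/4}).
\]
Taking real and imaginary parts proves \eqref{cusp}.

Finally, let $x\uparrow a$ and put $r=h(x)/2$. By \eqref{cusp}, we have $r=o(a-x)$, and the oscillation of $h$ on $[x-r,x+r]$ is $o(r)$. Theorem \ref{DFS} thus applies to the rescalings of $\psi/\sqrt\lambda$ in the discs $D_r(x+ih(x))\subset\HH$. The rescaled free boundaries are bounded in $C^{1,\gamma}$ and converge uniformly to a horizontal segment. They therefore converge in $C^1$, which gives $h'(x)\to0$.
\end{proof}

\subsection{The case without a sheet}

\begin{proposition}\label{propzero}
Let $\lambda=0$. Then $(h,\psi)$ is a Sadovskii vortex, $h'<0$ on $(0,a)$, and $h(x)/(a-x)\to\infty$ as $x\uparrow a$.
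\end{proposition}

\begin{proof}
\emph{Step 1. The graph.} We have $\Delta\psi=\omega\one_A$, so $\psi\in C^1(\overline\HH)\cap W^{2,s}_{loc}(\HH)$ for all $s<\infty$. The function $\one_A$ is nonincreasing in $|x|$ and in $y$. Hence $\psi_x$ is superharmonic in the quadrant $\{x>0,\ y>0\}$, and the function \eqref{U} satisfies
\[
\Delta U-\frac2yU_y=y\,\partial_y\Delta\psi-\Delta\psi\le0\quad\text{weakly in }\HH .
\]
Both functions are nonnegative and not identically zero, so they are positive in these domains. In particular, $\psi_y>0$ on $\Gamma$. By the implicit function theorem, $h\in C^1((-a,a))$, $h'<0$ on $(0,a)$, and $h(a-)=h(a)=0$. Together with Lemma \ref{lembdd}, this shows that $(h,\psi)$ is a Sadovskii vortex.

\emph{Step 2. The contact angle.} Take $(a,0)$ as the origin, with polar coordinates $(\rho,\theta)$. Along the axis, $\psi_y\le0$ just to the left of the origin and $\psi_y\ge0$ to the right. Thus $\nabla\psi(0)=0$. Hopf's lemma gives $\psi_x\ge c_0y$ in $\HH$ near the origin, for some $c_0>0$.

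Let $g$ be the odd extension of $\one_A$. By Lemma \ref{lembdd} and Liouville's theorem, the odd extension of $\psi$ satisfies
\[
\psi_y+i\psi_x=1+\frac{i\omega}{2\pi}\int_{\R^2}\frac{g(z')}{z-z'}\,dx'dy' .
\]
Subtract the value at $0$, and expand the kernel in the region $|z'|>2r$. For $|z|\le r$, we get $\psi_y+i\psi_x=J(r)z+O(r)$, and hence
\begin{equation}\label{corner}
\psi=J(r)\,xy+O(r^2),\qquad J(r)=\frac\omega\pi\int_{A\setminus D_{2r}}\frac{|\sin2\theta|}{\rho^2}\,dx\,dy .
\end{equation}
Here we used $A\subset\{\pi/2<\theta<\pi\}$.

Suppose that $J$ stays bounded as $r\to0$. Then $|A\cap D_r|=o(r^2)$. A subsequence of the functions $r^{-2}\psi(r\,\cdot)$ converges locally uniformly to a harmonic function that is odd in $y$ and bounded by $C|z|^2$. This function is $c_1xy$, and $c_1\ge c_0$. It is negative in the quadrant $\{x<0,\ y>0\}$, which contradicts $|A\cap D_r|=o(r^2)$.

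Therefore $J(r)\to\infty$. By \eqref{corner}, for each $\theta\in(\pi/2,\pi)$ the point $re^{i\theta}$ lies in $A$ when $r$ is small. Letting $\theta\downarrow\pi/2$ proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmex}]
For $0<\lambda<1$, existence and parts (1) and (2) follow from Propositions \ref{proplim} and \ref{propreg} and Lemmas \ref{lemouter} and \ref{lembdd}. Part (3) is Proposition \ref{propcusp}. For $\lambda=0$, use Propositions \ref{proplim} and \ref{propzero}. The scaling in Section \ref{secstream} gives any prescribed value of $\omega$.
\end{proof}

\end{document}
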